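\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}

\title{List recovery of Reed-Solomon codes is NP-hard\\ just past the Guruswami-Sudan bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In list recovery, a decoder receives $\ell$ candidate symbols for each of the $n$ positions of a codeword.
For Reed-Solomon codes, the Guruswami-Sudan algorithm solves this problem in polynomial time at every rate below $1/\ell$.
We show that this threshold is exact unless $\mathrm{P}=\mathrm{NP}$. For every power of two $\ell\geq 4$ and every fixed rate in $(1/\ell,1)$, it is NP-complete to decide whether even one codeword is consistent with the lists.
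For $\ell=2$ we obtain NP-completeness at rate $1/2+\eps$, once $n^{\eps}$ errors are allowed.
The reductions are deterministic, use fields of characteristic two and polynomial size, and rest on polynomials resembling those with which Mardia, Bartan and Wootters repair multiple failures.
They also show that soft-decision decoding of binary primitive BCH codes is NP-hard to approximate within any constant factor.
\end{abstract}

\section{Introduction}
In many decoding tasks, the receiver does not get one guess for each transmitted symbol, but a short list of guesses. Finding a codeword that is consistent with these lists is called \emph{list recovery}. For a Reed-Solomon code of length $n$ and dimension $k$, this is an interpolation problem: given a set $\Lambda_x$ of at most $\ell$ field elements for each evaluation point $x$, we want a polynomial $f$ of degree less than $k$ with $f(x)\in\Lambda_x$ for all $x$, or for most $x$. The problem arises in concatenated and soft-decision decoding. In cryptography it is known as noisy polynomial interpolation~\cite{NP99,BN00}.

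The standard tool is the algorithm of Guruswami and Sudan~\cite{GS99}. Given any $M$ points in the plane, it finds all polynomials of degree less than $k$ that pass through more than $\sqrt{(k-1)M}$ of them. It therefore solves list recovery whenever the rate $k/n$ is below $1/\ell$.

Not far above this rate, there may be too many solutions to write down. Guruswami and Rudra~\cite{GR06} showed that this happens at rate about $1/(\ell-1)$ when every list is the subfield $\FF_\ell$. However, the solutions in their example form a vector space, and it is easy to find one. This leaves open whether the Guruswami-Sudan bound limits algorithms that need only find \emph{one} solution, or decide if there is one. In this work we show that it does.

\subsection{Previous work and our contributions}
Goldreich, Rubinfeld and Sudan~\cite{GRS00} proved that deciding whether a low-degree polynomial passes through a given number of given points is NP-complete. In their instances the agreement exceeds the degree only by a constant, which for list recovery means rate $1-o(1)$. For ordinary decoding ($\ell=1$), Guruswami and Vardy~\cite{GV05} proved NP-hardness at radius $n-k-1$ and asked how far the hard range extends. It has been extended by Gandikota, Ghazi and Grigorescu~\cite{GGG18} and by Wan and Zhang~\cite{WZ26}, and Cheng and Wan~\cite{CW07} gave reductions from the discrete logarithm problem. To our knowledge, no NP-hardness result was known with constant $\ell$, constant rate, and agreement exceeding $k$ by $\Omega(n)$.

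On the algorithmic side, Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26} recently decoded Reed-Solomon codes over prime fields up to capacity. Jeronimo~\cite{Jer26} extended this to list recovery: over prime fields of polynomial size, the problem is in P for every constant $\ell$ and every constant rate below $1$. In small characteristic, Alrabiah, Goyal and Guruswami~\cite{AGG26}, Zhu~\cite{Zhu26}, and Dao, Kominers, Thaler and Zheng (see~\cite{AGG26}) found received words with $n^{\Omega(\log n)}$ codewords just outside the Johnson radius. As with~\cite{GR06}, these are lower bounds on the size of the output.

Part of our motivation comes from distributed storage. Building on~\cite{GW17,DM17}, Mardia, Bartan and Wootters~\cite{MBW} repair a set $I$ of failed nodes with the polynomials
\begin{equation}\label{eq:repair}
\frac{L_W\big(\zeta\cdot F_I(X)\cdot X^{p-1}\big)}{F_I(X)},
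\end{equation}
where $L_W$ is a linearized polynomial, such as the trace, and $F_I$ is the vanishing polynomial of $I$. These polynomials have low degree and take few values at each point outside $I$, while a Vandermonde argument shows that their values on $I$ have full rank. We read the few values as short lists. Our polynomials have similar features, and we use their freedom on a small set as room to store an NP witness. A reduction also needs a converse, which has no counterpart in repair: \emph{every} polynomial that respects the lists must obey relations that let us check the witness.

Our results are as follows.
\begin{enumerate}
\item We give a framework (Theorem~\ref{thm:framework}) for writing constraint satisfaction problems into the values of subfield-valued polynomials.
\item We instantiate the framework in two ways.
\begin{itemize}
\item Let $\ell\geq4$ be a power of two. Theorem~\ref{thm:main} shows that error-free list recovery is NP-complete at every fixed rate in $(1/\ell,1)$. At rate $1/\ell+\eps$, this holds for full-length codes.
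\item Let $\ell=2$. Theorem~\ref{thm:binary} shows that list recovery from $n^{\eps}$ errors is NP-complete at rate $1/2+\eps$. It also shows that soft-decision decoding of binary primitive narrow-sense BCH codes is NP-hard to approximate within any constant factor. Hardness for general linear codes is classical~\cite{BMT78}, but we know of no earlier result for this family.
\end{itemize}
\end{enumerate}
In particular, the threshold $\sqrt{(k-1)M}$ of~\cite{GS99} cannot be lowered to $(1-\eps)\sqrt{(k-1)M}$ for any $\eps>0$ unless $\mathrm{P}=\mathrm{NP}$, even for the decision problem. Under the same assumption, the list recovery algorithm of~\cite{Jer26} has no analog in characteristic two, even for finding a single codeword. We note that our reductions need $\ell\geq2$, and do not cover ordinary decoding.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and defines the problems. Section~\ref{sec:framework} contains the framework. Section~\ref{sec:rs} contains the two constructions and the hardness proofs.

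\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
\paragraph{Finite field notation.}
All fields have characteristic two. We write $B=\FF_\ell$, and $F$ is an extension of $B$ of degree $t$ and size $n=\ell^t$. The trace from $F$ to a subfield $K$ is $\tr_{F/K}$. For $I\subseteq F$ we set $F_I(X)=\prod_{x\in I}(X-x)$. We identify a polynomial of degree less than $n$ with the function it defines on $F$.

\paragraph{Functions on cubes.}
A \emph{cube} of dimension $u$ is a set
\[ U=\{\beta_0+s_1\beta_1+\cdots+s_u\beta_u \,:\, s\in\{0,1\}^u\}\subseteq F, \]
where $\beta_1,\ldots,\beta_u$ are linearly independent over $\FF_2$. Every function $U\to F$ has a unique expansion $\sum_{J\subseteq[u]}c_J\prod_{i\in J}s_i$. Its \emph{order} is the largest $|J|$ with $c_J\neq0$. We use the following standard facts.
\begin{itemize}
\item An additive map, such as $x\mapsto x^{2^j}$, has order at most $1$.
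\item The order of a product is at most the sum of the orders. Squaring does not change the order, so taking a trace does not increase it.
\item A function of order less than $u$ sums to zero over $U$.
\end{itemize}

\begin{lemma}\label{lem:cube}
Let $\lambda_1,\ldots,\lambda_u:F\to F$ be additive maps such that the matrix $(\lambda_j(\beta_i))_{i,j\in[u]}$ is invertible. Then every function on $U$ of order at most $r$ is an $F$-linear combination of products of at most $r$ distinct maps $\lambda_j$.
\end{lemma}
\begin{proof}
By invertibility, $1,\lambda_1,\ldots,\lambda_u$ span the functions of order at most $1$. So the functions of order at most $r$ are spanned by products of at most $r$ maps $\lambda_j$, with repetitions allowed. Since $\lambda_j^2$ is additive, a product with a repeated factor has order at most $r-1$. The lemma follows by induction on $r$.
\end{proof}

\subsection{Definitions}
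\paragraph{The list recovery problem.}
\begin{definition}
An instance of \emph{$\ell$-list recovery} consists of a finite field, a set of evaluation points in it, a list $\Lambda_x$ of at most $\ell$ field elements for each evaluation point $x$, a dimension $k$, and an error bound $\tau$. The question is whether some polynomial $f$ of degree less than $k$ has $f(x)\in\Lambda_x$ for all but at most $\tau$ evaluation points $x$.
\end{definition}
The \emph{length} of an instance is the number of evaluation points, and its \emph{rate} is $k$ divided by the length. It is \emph{full-length} if every field element is an evaluation point, and \emph{error-free} if $\tau=0$. The problem is in NP. By~\cite{GS99}, an instance of length $n$ can be solved in time polynomial in $n$ and the field size if $n-\tau>\sqrt{\ell n(k-1)}$.

\paragraph{Subfield-valued polynomials and BCH codes.}
For $d<n-1$, let
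\[ \cB(F,d)=\{f\in F[X] \,:\, \deg f\leq d,\ f(x)\in B\text{ for all }x\in F\}. \]
Evaluating these polynomials on $F\setminus\{0\}$ gives the primitive narrow-sense BCH code over $B$ with designed distance $n-1-d$; see~\cite{MS77}.

\begin{definition}
In \emph{soft-decision decoding} of a binary code, we are given a received bit and a nonnegative integer weight for each position. The goal is to minimize, over all codewords, the total weight of the positions where the codeword differs from the received word.
\end{definition}
This is maximum-likelihood decoding when the weights are the magnitudes of the log-likelihood ratios.

\section{Framework}\label{sec:framework}
The lists $\Lambda_x=B$ restrict a polynomial of degree at most $d$ to $\cB(F,d)$, and the list $\{0\}$ forces a zero. We look for zeros that leave a simple and exactly known set of possibilities on a small cube.

\begin{definition}\label{def:window}
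An \emph{$(r,u)$-window} for $\cB(F,d)$ is a pair $(Z,U)$ of disjoint subsets of $F\setminus\{0\}$, where $U$ is a cube of dimension $u$, with the following properties:
\begin{enumerate}
\item Every function $U\to B$ of order at most $r$ is the restriction of some $f\in\cB(F,d)$ that vanishes on $Z$.
\item Every $f\in\cB(F,d)$ that vanishes on $Z$ has order at most $r$ on $U$.
\end{enumerate}
\end{definition}
In other words, shortening the BCH code on $Z$ and puncturing it outside $U$ leaves exactly a Reed-Muller code. The next theorem says that a window can store $2^r$ variables and display the sum of any three of them.

\begin{theorem}\label{thm:framework}
Let $r\geq1$, let $(Z,U)$ be an $(r,64r)$-window for $\cB(F,d)$, and let $V$ be a set of size at most $2^r$. In time polynomial in $n$, we can find a set $Z'$ with $Z\subseteq Z'\subseteq Z\cup U$, and distinct points $p_A\in U\setminus Z'$ for the sets $A\subseteq V$ with $1\leq|A|\leq3$, such that the following holds. For every $f\in\cB(F,d)$ that vanishes on $Z'$, there is an assignment $\chi:V\to B$ with
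\begin{equation}\label{eq:sums}
f(p_A)=\sum_{v\in A}\chi(v)\qquad\text{for all }A.
\end{equation}
Conversely, every $\chi:V\to B$ arises from such an $f$.
\end{theorem}
\begin{proof}
We first build a superimposed code in the manner of Kautz and Singleton~\cite{KS64}. Greedily choose words in $[64]^r$, any two of which agree in fewer than $r/3$ places. Each choice rules out at most $2^r\cdot64^{2r/3}=32^r$ words, so we obtain at least $2^r$ words. This takes polynomial time, because $64^r\leq|U|\leq n$. The graph of a word is an $r$-element subset of $[r]\times[64]$, which we identify with $[64r]$. We thus have sets $I_v\subseteq[64r]$ of size $r$, one for each $v\in V$, whose pairwise intersections have size less than $r/3$. Let $J_A=\bigcup_{v\in A}I_v$. For $|A|\leq3$ we have
\begin{equation}\label{eq:cover}
I_v\subseteq J_A\quad\text{if and only if}\quad v\in A.
\end{equation}

For $J\subseteq[64r]$, let $\pi_J$ be the point of $U$ whose coordinate vector $s$ is the indicator of $J$. Set $p_A=\pi_{J_A}$ and
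\[ Z'=Z\cup\{\pi_J \,:\, |J|\leq r\text{ and }J\neq I_v\text{ for all }v\in V\}. \]
The points $p_A$ are distinct by~\eqref{eq:cover}. They avoid $Z'$, because $J_A$ either is some $I_v$ or has more than $r$ elements.

Let $\psi=\sum_{|J|\leq r}c_J\prod_{i\in J}s_i$, so that $\psi(\pi_J)=\sum_{J'\subseteq J}c_{J'}$. By induction on $|J|$, the function $\psi$ vanishes at all $\pi_J$ with $|J|<r$ exactly when $c_J=0$ for all such $J$. In that case $\psi(\pi_J)=c_J$ whenever $|J|=r$. So the $B$-valued functions of order at most $r$ that vanish on $Z'\cap U$ are exactly
\[ \psi=\sum_{v\in V}\chi(v)\prod_{i\in I_v}s_i,\qquad \chi:V\to B. \]
By~\eqref{eq:cover}, this function has value $\sum_{v\in A}\chi(v)$ at $p_A$. Both directions now follow from Definition~\ref{def:window}.
\end{proof}

\section{Hardness of list recovery for RS codes}\label{sec:rs}
In this section we construct windows with $d\approx n/\ell$ and $n=2^{O(u)}$. There are two constructions, one for $\ell\geq4$ and one for $\ell=2$. We begin with the part that they share.

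Fix a constant $D\geq5$, suppose that $t\geq D$, and let
\begin{equation}\label{eq:d}
d=\sum_{j\geq0,\ jD\leq t-1}\ell^{\,t-1-jD},\qquad\text{so that}\qquad \frac n\ell\leq d<\frac n\ell\cdot\frac1{1-\ell^{-D}}.
\end{equation}
For $S\subseteq\ZZ_t=\{0,\ldots,t-1\}$, let $e(S)=\sum_{i\in S}\ell^i$. We call $S$, and the monomial $x^{e(S)}$, \emph{separated} if distinct elements of $S$ have cyclic distance at least $D$. As a function on $F$, the $\ell$'th power of $x^{e(S)}$ is $x^{e(S+1)}$. The following is the classical description of a BCH code by cyclotomic cosets, which also underlies~\cite{GR06}.

\begin{proposition}\label{prop:digits}
$\cB(F,d)$ consists exactly of the $B$-valued $F$-linear combinations of separated monomials. In particular, it contains the trace to $B$ of every linear combination of separated monomials.
\end{proposition}
\begin{proof}
If $S$ is separated, then its elements in decreasing order are at most $t-1,t-1-D,\ldots$, so $e(S)\leq d$. Conversely, let $f\in\cB(F,d)$. Then $f^\ell\equiv f$ modulo $X^n-X$. Since $d<n-1$, the set of exponents of $f$ is therefore closed under rotating the $t$ digits in base $\ell$. Rotate any nonzero digit of an exponent into the top position. The result is at most $d$, whose top $D$ digits are $1,0,\ldots,0$. So this digit is $1$, and it is followed by $D-1$ zeros.
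\end{proof}

\paragraph{Parameters.}
Let $1\leq r\leq u$. We set
\[ (L,\sigma)=\begin{cases}(2D,\ \ell^D)&\text{if }\ell\geq4,\\ (D+1,\ 1)&\text{if }\ell=2,\end{cases}
\qquad q=\ell^L,\qquad m=(q-1)(u+1), \]
and we work in the tower
\[ B\ \subset\ K=\FF_q\ \subset\ H=\FF_{q^m}\ \subset\ F=\FF_{q^{2m}}. \]
Thus $t=2Lm$, and $n=2^{O(u)}$ for fixed $\ell$ and $D$. For any $x\in F$ we write $x_j=x^{q^j}$. Let $\nu=(n-1)/(q-1)$. The norm to $K$ and the trace to $H$ are
\[ N(x)=x^\nu=x_0x_1\cdots x_{2m-1}\qquad\text{and}\qquad w(x)=x_0+x_m. \]
For $y\in H$, the \emph{fiber} $\Pi_y=\{x\in F: w(x)=y\}$ is a coset of $H$, and on it we have $x_{j+m}=x_j+y_j$.

Choose $c\in K\setminus\{0,1\}$, and choose $\alpha,\beta\in H$ of degrees $m$ and $u+1$ over $K$, respectively. Define
\begin{align*}
Y&=\mathrm{span}_{\FF_2}\{1,\alpha,\ldots,\alpha^{m-r-1}\}, &
U&=\beta^u+\mathrm{span}_{\FF_2}\{1,\beta,\ldots,\beta^{u-1}\},\\
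Z_1&=\{x\in F: N(x)=c\}, &
Z_2&=\textstyle\bigcup_{y\in Y\setminus\{0\}}\Pi_y,
\end{align*}
and let $Z=Z_1\cup Z_2$. All of these can be found deterministically in time polynomial in $n$ by exhaustive search. The points of $U$ are nonzero elements of $K(\beta)\subseteq H$, and $F$ has degree $2(q-1)$ over $K(\beta)$. Hence
\begin{equation}\label{eq:onU}
w(x)=0\quad\text{and}\quad N(x)=1\qquad\text{for all }x\in U.
\end{equation}
In particular $Z$ and $U$ are disjoint, and neither contains $0$.

We have $F_{Z_1}(X)=X^\nu-c$. Let $\kappa=F_{Z_1}^{\,\sigma}=(N-c)^\sigma$, which takes values in $K$. Our analog of~\eqref{eq:repair} is
\begin{equation}\label{eq:ours}
f=\tr_{F/B}(\zeta\cdot\kappa\cdot g),
\end{equation}
where the free factor $g$ is \emph{multilinear}, meaning an $F$-linear combination of products of distinct functions among $x_0,\ldots,x_{2m-1}$. The zeros on $Z_1$ will force a polynomial to have essentially the form~\eqref{eq:ours}. The zeros on $Z_2$ will then bound the order of $g$ on $U$, by the next lemma. Say that $g$ is \emph{flat} on a fiber if it agrees there with a linear combination of $1$ and $N$.

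\begin{lemma}\label{lem:core}
\begin{enumerate}
\item[(a)] Every $\psi:U\to F$ of order at most $r$ is the restriction of a multilinear function that vanishes on $Z_2$.
\item[(b)] If a multilinear function $g$ is flat on $\Pi_y$ for all $y\in Y\setminus\{0\}$, then $g$ has order at most $r$ on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Evaluating $x_0,\ldots,x_{u-1}$ at $1,\beta,\ldots,\beta^{u-1}$ gives a Vandermonde matrix with the distinct nodes $\beta^{q^j}$. By Lemma~\ref{lem:cube}, we can write $\psi=\sum_Ic_I\prod_{j\in I}x_j$ on $U$, where $I$ ranges over the subsets of $\{0,\ldots,u-1\}$ of size at most $r$.

For each $I$, choose $m-r$ indices $j\in\{0,\ldots,m-1\}\setminus I$. Evaluating the corresponding maps $y\mapsto y_j$ at the basis of $Y$ gives a Vandermonde matrix with the distinct nodes $\alpha^{q^j}$. By Lemma~\ref{lem:cube}, some linear combination $h_I$ of products of distinct maps $y_j$ with $j\notin I$ is $1$ at $0$ and vanishes on the rest of $Y$. Let
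\[ g(x)=\sum_Ic_I\cdot h_I(w(x))\cdot\prod_{j\in I}x_j. \]
This is multilinear because $w(x)^{q^j}=x_j+x_{j+m}$. It vanishes on $Z_2$, and it equals $\psi$ on $U$ by~\eqref{eq:onU}.

(b) For $a\in\{0,1,2\}^m$, indexed by $0\leq j<m$, let $|a|$ be the number of nonzero entries, and let
\[ \phi_a(x)=\prod_{j\,:\,a_j=1}x_j\prod_{j\,:\,a_j=2}x_jx_{j+m}. \]
In a multilinear monomial, each pair $\{j,j+m\}$ contributes one of the factors $1$, $x_j$, $x_jx_{j+m}$, or $x_{j+m}=x_j+w(x)^{q^j}$. Expanding the factors of the last kind gives
\[ g(x)=\sum_ah_a(w(x))\cdot\phi_a(x), \]
where $h_a(y)$ is a linear combination of products of distinct $y_j$ with $a_j=0$. In particular, $h_a$ has order at most $m-|a|$ on $Y$.

On $\Pi_y$, the substitution $x_{j+m}=x_j+y_j$ turns $\phi_a$ into a monic polynomial in $x$ of degree $\sum_ja_jq^j$. These degrees are distinct and less than $q^m=|\Pi_y|$, so the $\phi_a$ are linearly independent on $\Pi_y$. Two of them are $\phi_{(0,\ldots,0)}=1$ and $\phi_{(2,\ldots,2)}=N$. For every other $a$, flatness implies that $h_a$ vanishes on $Y\setminus\{0\}$. If moreover $|a|>r$, then $h_a$ has order less than $\dim Y=m-r$. It therefore sums to zero over $Y$, and so $h_a(0)=0$.

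By~\eqref{eq:onU}, the restriction of $g$ to $U$ is thus a linear combination of the $\phi_a$ with $|a|\leq r$. On $U$ we have $x_jx_{j+m}=x_j^2$, which is additive. So $\phi_a$ has order at most $|a|$ on $U$, which proves (b).
\end{proof}

It remains to pass from $f$ to $g$. For $i\in\ZZ_L$, define the \emph{class} $P_i=\{j\in\ZZ_t: j\equiv i\pmod L\}$. Then $x^{e(P_i)}=N^{\ell^i}$, and the multilinear monomials are the $x^{e(I)}$ with $I\subseteq P_0$. We call $S$, and the monomial $x^{e(S)}$, \emph{periodic} if $S$ is a union of classes (possibly empty).

\begin{lemma}\label{lem:sufficient}
Suppose that the following three conditions hold.
\begin{enumerate}
\item[(i)] For every $I\subseteq P_0$, the function $x^{e(I)}N^\sigma$ is a separated monomial.
\item[(ii)] Let $S\neq S'$ be separated, with $e(S)\equiv e(S')\pmod\nu$. Then either both sets are periodic, or for some $i$ and some $I\subseteq P_i$, the functions $x^{e(S)}$ and $x^{e(S')}$ are $x^{e(I)}$ and $x^{e(I)}N^{\sigma\ell^i}$ in some order.
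\item[(iii)] Let $g$ be multilinear and $K$-valued. Let $\rho$ be a $B$-valued linear combination of separated periodic monomials, and suppose that $\rho$ vanishes on $Z_1$. If $\tr_{K/B}(\kappa g)+\rho$ vanishes on a fiber $\Pi_y$ with $y\neq0$, then $g$ is flat on $\Pi_y$.
\end{enumerate}
Then $(Z,U)$ is an $(r,u)$-window for $\cB(F,d)$.
\end{lemma}
\begin{proof}
Let $\psi:U\to B$ have order at most $r$, and let $g$ be its extension from Lemma~\ref{lem:core}(a). Choose $\zeta$ with $\tr_{F/B}(\zeta(1-c)^\sigma)=1$, and define $f$ by~\eqref{eq:ours}. Since $\kappa=N^\sigma-c^\sigma$, condition (i) and Proposition~\ref{prop:digits} give $f\in\cB(F,d)$. This $f$ vanishes on $Z_1$ and $Z_2$. It equals $\psi$ on $U$, by~\eqref{eq:onU} and the $B$-linearity of the trace.

Conversely, suppose that $f\in\cB(F,d)$ vanishes on $Z$. Then $X^\nu-c$ divides $f$. Reduction modulo $X^\nu-c$ preserves exponents modulo $\nu$, so the terms of $f$ with any one residue modulo $\nu$ have a sum that vanishes on $Z_1$. Monomials with the same residue are proportional on $Z_1$. Hence $f$ is a linear combination of binomials $x^{e(S)}-\gamma x^{e(S')}$ that vanish on $Z_1$, with $S$ and $S'$ as in (ii).

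In the second case of (ii), a binomial that vanishes on $Z_1$ must be a scalar multiple of $x^{e(I)}\kappa^{\ell^i}$. Here $x^{e(I)}$ is the $\ell^i$'th power of a multilinear monomial. Collecting terms,
\[ f=\sum_{i=0}^{L-1}(\kappa g_i)^{\ell^i}+\rho_0, \]
where each $g_i$ is multilinear, and $\rho_0$ is a linear combination of separated periodic monomials that vanishes on $Z_1$. Choose $\theta\in F$ with $\tr_{F/B}(\theta)=1$. Since $f$ is $B$-valued and $\kappa$ is $K$-valued,
\begin{equation}\label{eq:normal}
f=\tr_{F/B}(\theta f)=\tr_{K/B}(\kappa g)+\rho,\qquad\text{where}\quad g=\tr_{F/K}\Big(\sum_i\theta^{\ell^{-i}}g_i\Big),\quad\rho=\tr_{F/B}(\theta\rho_0).
\end{equation}
The functions $g$ and $\rho$ are as in (iii). Since $f$ vanishes on $Z_2$, condition (iii) and Lemma~\ref{lem:core}(b) show that $g$ has order at most $r$ on $U$. Both $\kappa$ and $\rho$ are constant on $U$ by~\eqref{eq:onU}, so $f$ has order at most $r$ on $U$ as well.
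\end{proof}

\subsection{Main construction}
\begin{theorem}\label{thm:main}
Let $\ell\geq4$ be a power of two. Error-free $\ell$-list recovery in characteristic two is NP-complete in each of the following settings:
\begin{enumerate}
\item[(a)] full-length instances of rate at most $1/\ell+\eps$, for any fixed $\eps>0$;
\item[(b)] instances of length $n'$ and dimension $\lfloor Rn'\rfloor$ over fields of size at most $(n')^2$, for any fixed rational $R\in(1/\ell,1)$.
\end{enumerate}
\end{theorem}

\begin{remark}[Tightness]
Below rate $1/\ell$ the problem is in P by~\cite{GS99}, so the threshold is exact. In (a), the code depends only on its length, and the only lists used are $\{0\}$, $B\setminus\{0\}$ and $B$. For an arbitrary integer $\ell\geq4$, rounding down to a power of two gives hardness at all fixed rational rates in $[2/\ell,1)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
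Here $L=2D$ and $\sigma=\ell^D$. We first check the conditions of Lemma~\ref{lem:sufficient}. Condition (i) holds because $N^\sigma=x^{e(P_D)}$ and $P_0\cup P_D$ is separated.

\begin{claim}
Condition (ii) holds.
\end{claim}
\begin{proof}
Multiplying the congruence by $q-1$, and using $q\cdot e(S)\equiv e(S+L)\pmod{n-1}$, we get
\[ e(S+L)+e(S')\equiv e(S)+e(S'+L)\pmod{n-1}. \]
The digits on each side are at most $2<\ell-1$. So both sides are less than $n-1$, and they agree digit by digit. This says that the difference of indicators $\delta=1_S-1_{S'}$ is constant on each class.

Suppose that one of the two sets is not periodic, so that it meets some class $P_i$ in a nonempty proper subset $I$. The constant value of $\delta$ on $P_i$ must then be $0$, so $S\cap P_i=S'\cap P_i=I$. If $\delta\neq0$ on a class $P_{i'}$, then one of the two sets contains $I\cup P_{i'}$, and separation forces $i'=i+D$. Since $S\neq S'$, it follows that $\delta$ is nonzero exactly on $P_{i+D}$. Say $S\supseteq P_{i+D}$. Separation gives $S\subseteq P_i\cup P_{i+D}$. Thus $S=I\cup P_{i+D}$ and $S'=I$, as required.
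\end{proof}

\begin{claim}
Condition (iii) holds.
\end{claim}
\begin{proof}
On $\Pi_y$, both $g$ and $N$ are polynomials in $x_0,\ldots,x_{m-1}$ of degree at most $2$ in each variable. The polynomial $N=\prod_{j<m}x_j(x_j+y_j)$ has no constant term. By assumption, on $\Pi_y$ we have
\begin{equation}\label{eq:fiber}
0=\sum_{i=0}^{L-1}\big(N^{\ell^{i+D}}-c^{\ell^{i+D}}\big)\,g^{\ell^i}+\rho,
\end{equation}
where we reduce $i+D$ modulo $L$. Recall that $\rho$ is a linear combination of products of distinct $N^{\ell^i}$. So the right-hand side is a polynomial of degree at most $2$ in each of the $Lm$ quantities $x_j^{\ell^i}$, where $i<L$ and $j<m$. Distinct monomials of this kind are distinct powers of $x$, with exponents below $\ell^{Lm}=|\Pi_y|$. Therefore~\eqref{eq:fiber} holds as a formal identity in $Lm$ independent variables.

Now set all variables with $i\neq0$ to zero. For each $i\neq0$, this sends $N^{\ell^i}$ to $0$ and $g^{\ell^i}$ to a constant. What remains of~\eqref{eq:fiber} says that $c^{\sigma}g$ is a linear combination of $1$ and $N$.
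\end{proof}

So $(Z,U)$ is an $(r,u)$-window. We reduce from graph $\ell$-colorability, which is NP-complete for every fixed $\ell\geq3$~\cite{GJ79}. Given a graph $(V,E)$ with $|V|\geq2$, let $r=\lceil\log_2|V|\rceil$ and $u=64r$, so that $n=|V|^{O(1)}$. Apply Theorem~\ref{thm:framework}, set $k=d+1$, and for $x\in F$ define
\begin{equation}\label{eq:lists}
\Lambda_x=\begin{cases}\{0\}&\text{if }x\in Z',\\ B\setminus\{0\}&\text{if }x=p_A\text{ for an edge }A\in E,\\ B&\text{otherwise.}\end{cases}
\end{equation}
A polynomial of degree less than $k$ respects these lists exactly when it lies in $\cB(F,d)$, vanishes on $Z'$, and is nonzero at $p_A$ for all $A\in E$. By~\eqref{eq:sums}, such a polynomial exists if and only if some $\chi:V\to B$ has $\chi(v)+\chi(v')\neq0$ for every edge $\{v,v'\}$. In characteristic two, this says that $\chi$ is a proper $\ell$-coloring. By~\eqref{eq:d}, the rate is at most $1/\ell+\eps$ when the constant $D$ is large enough. This proves (a).

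For (b), take $D$ large enough that $k\leq Rn$. As $j$ increases from $0$, the quantity $k+j-\lfloor R(n+j)\rfloor$ starts at most $0$, rises in steps of $0$ or $1$, and is positive once $j>n/(1-R)$. So it vanishes for some $j=O(n)$. For large $D$ we can choose a set $J$ of $j$ points in $\FF_{n^2}\setminus F$. Give these points the list $\{0\}$, multiply each old list $\Lambda_x$ by $F_J(x)$, and raise the dimension to $k+j$. The new solutions are the polynomials $F_J\cdot f$, where $f\in\FF_{n^2}[X]$ has degree less than $k$ and respects the old lists. Any such $f$ lies in $F[X]$ by interpolation, so the answer is unchanged.
\end{proof}

\subsection{Alternate construction for lists of size two}
In characteristic two, a list of size one or two is an affine subspace over $\FF_2$. Error-free $2$-list recovery is therefore linear algebra at every rate. A few errors make the problem hard, again right at the Guruswami-Sudan bound.

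\begin{theorem}\label{thm:binary}
Fix $\eps>0$.
\begin{enumerate}
\item[(a)] The $2$-list recovery problem is NP-complete for instances of length $n'$, rate at most $1/2+\eps$ and error bound $\tau\leq(n')^{\eps}$, over fields of characteristic two and size at most $2n'$.
\item[(b)] Soft-decision decoding of binary primitive narrow-sense BCH codes with relative designed distance at least $1/2-\eps$ is NP-hard to approximate within any constant factor, even with polynomially bounded weights.
\end{enumerate}
\end{theorem}

We use the following lemma, whose proof is in Section~\ref{sec:pfbinary}.

\begin{lemma}\label{lem:binary}
If $\ell=2$, then $(Z,U)$ is an $(r,u)$-window for $\cB(F,d)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
We first show that a few errors do not allow a polynomial to leave $\cB(F,d)$. The differential identity behind this is well known for subfield-valued polynomials; a form of it also appears in~\cite{AGG26}.

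\begin{claim}\label{claim:stable}
If $\deg f\leq d$, and $f(x)\in\FF_2$ for more than $(n+d)/2$ points $x\in F$, then $f\in\cB(F,d)$.
\end{claim}
\begin{proof}
Let $\Phi=f^2+f+(X^n+X)f'$. Since $f''=0$ in characteristic two, we have $\Phi'=0$. So every $x\in F$ with $f(x)\in\FF_2$ is a root of $\Phi$ of multiplicity at least two. As $\deg\Phi\leq n+d$, this gives $\Phi=0$, and hence $f^2+f$ vanishes on $F$.
\end{proof}

For (a), we reduce from Max-Cut~\cite{GJ79}: given a graph $(V,E)$ and $\tau\leq|E|$, is there a $2$-coloring with at most $\tau$ monochromatic edges? Take $r$ and $u$ as in the proof of Theorem~\ref{thm:main}. By Lemma~\ref{lem:binary} we may apply Theorem~\ref{thm:framework} and define the lists~\eqref{eq:lists}.

To prevent errors on $Z'$, we divide by its vanishing polynomial. Our instance has evaluation points $F\setminus Z'$, lists $\Lambda_x/F_{Z'}(x)$, dimension $d+1-|Z'|$, and error bound $\tau$. Since $q\geq64$, we have
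\[ |Z'|\leq\nu+2^m\sqrt n+2^u\leq n/4\qquad\text{and}\qquad \tau\leq2^u\leq2^m=n^{1/(2L)}\leq n/8. \]
So the length is $n'\geq3n/4$, the dimension is positive, and the rate is at most $(d+1)/n$. For large $D$, these parameters are as claimed.

Multiplication by $F_{Z'}$ identifies the solutions with the polynomials $f$ of degree at most $d$ that vanish on $Z'$ and miss at most $\tau$ of the lists~\eqref{eq:lists}. By~\eqref{eq:d} we have $d<0.52n$, so $n-\tau>(n+d)/2$. Claim~\ref{claim:stable} then shows that every such $f$ lies in $\cB(F,d)$. By~\eqref{eq:sums}, the number of lists missed by a member of $\cB(F,d)$ that vanishes on $Z'$ is the number of monochromatic edges of the corresponding coloring $\chi$. Every coloring occurs, so this proves (a).

For (b), we use H{\aa}stad's theorem~\cite{Has01}: for every $\gamma>0$, given $M$ linear equations over $\FF_2$ in three variables each, it is NP-hard to tell whether some assignment violates at most $\gamma M$ of them or every assignment violates at least $(1/2-\gamma)M$. Thus the least number of violated equations is NP-hard to approximate within any constant factor.

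Given such a system on variables $V$, repeatedly remove pairs of equations with the same variables and different right-hand sides. Each removal lowers the number of violated equations by exactly one, for every assignment. So it suffices to approximate the optimum of the remaining system. Apply Theorem~\ref{thm:framework}. If a triple $A$ appears in the system, let the received bit at $p_A$ be its right-hand side, and let the weight be its number of appearances. Give each point of $Z'$ the bit $0$ and weight $M+1$, and give all other positions weight $0$. The zero codeword costs at most $M$, so an optimal codeword vanishes on $Z'$. By~\eqref{eq:sums}, the optimal cost is exactly the least number of violated equations.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:binary}}\label{sec:pfbinary}
Here $L=D+1$ and $\sigma=1$. We again check the conditions of Lemma~\ref{lem:sufficient}. The new difficulty is that sums of exponents now produce carries. For $I\subseteq P_i$ we have
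\begin{equation}\label{eq:carry}
x^{e(I)}N^{2^i}=x^{e(S)},\qquad\text{where }S=(P_i\setminus I)\cup(I+1).
\end{equation}
Consecutive elements of this set $S$ are between $D$ and $D+2$ apart. So $S$ is separated, which gives condition (i). Moreover, since $D+2<2D$, no separated set properly contains $S$.

\begin{claim}
Condition (ii) holds.
\end{claim}
\begin{proof}
View $\delta=1_S-1_{S'}$ as a cyclic string of signed binary digits, with value $\sum_j\delta_j2^j$ modulo $n-1$. Nonzero digits of the same sign are at distance at least $D$. So adjacent nonzero digits occur only in disjoint pairs, of the form $(\delta_j,\delta_{j+1})=(-b,b)$ with $b=\pm1$. Replace each such pair by $(b,0)$, and call the result $\eta$. The string $\eta$ is nonzero, has the same value as $\delta$, and has no two adjacent nonzero digits. It has at most two nonzero digits among any five consecutive positions.

Let $\eta'$ be the rotation of $\eta$ by $L$ places. Since $n-1$ divides $(q-1)(e(S)-e(S'))$, the strings $\eta$ and $\eta'$ have the same value modulo $n-1$. Among any five consecutive positions there is one where both strings are zero. Rotate both strings so that this is the top position. Their values as integers then have absolute value less than $n/2$, so they are equal. An integer has at most one signed binary expansion with no adjacent nonzero digits, because its residue modulo $4$ determines the lowest digit. Hence $\eta=\eta'$, so $\eta$ is constant on each class.

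After possibly exchanging $S$ and $S'$, we have $\eta=1$ on some class $P_i$. For each $j\in P_i$, either $\delta_j=1$ is an unpaired digit, or $(\delta_j,\delta_{j+1})=(-1,1)$. Let $I$ be the set of $j\in P_i$ of the second kind, so that $I\subseteq S'$. Then $S$ contains the set in~\eqref{eq:carry}, and therefore equals it.

In particular, $S$ is disjoint from $S'$, and every pair in $\delta$ begins at an element of $I$. So $S'\setminus I$ is exactly the set where $\eta=-1$, which is a union of classes. If it is empty, then $S'=I$, and~\eqref{eq:carry} gives the second case of (ii). Otherwise $S'\setminus I$ contains a class, and $S'$ can contain nothing else. Then $I=\emptyset$, and both sets are periodic.
\end{proof}

\begin{claim}
Condition (iii) holds.
\end{claim}
\begin{proof}
We first remove $\rho$. The separated periodic monomials are $1$ and the $N^{2^i}$. Since $\rho$ vanishes on $Z_1$, it is a linear combination of the $\kappa^{2^i}$. The computation in~\eqref{eq:normal} then gives $\rho=\tr_{K/B}(\kappa\gamma)$ for a constant $\gamma\in K$. Adding $\gamma$ to $g$ does not affect flatness, so we may assume that $\rho=0$.

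Fix $\xi\in\Pi_y$, and write the points of the fiber as $\xi+z$ with $z\in H$. Then $g$ and $N$ are obtained by substituting $T_j=z_j$ into polynomials $\hat g,\hat N\in F[T_0,\ldots,T_{m-1}]$ of degree at most $2$ in each variable. Explicitly,
\[ \hat N=\prod_{j<m}(T_j+\xi_j)(T_j+\xi_{j+m}),\qquad\text{where }\xi_j+\xi_{j+m}=y_j\neq0. \]
Write $G=(\hat N-c)\,\hat g=\sum_aG_aT^a$, with $G_a=0$ unless $a\in\{0,\ldots,4\}^m$. The monomial $T^a$ evaluates to $z^{[a]}$, where $[a]=\sum_ja_jq^j$. The values of $G$ lie in $K$ and have trace zero, so
\[ \sum_{s=-2}^{L-3}\ \sum_aG_a^{2^s}z^{2^s[a]}=0\qquad\text{for all }z\in H, \]
where nonzero exponents are read modulo $|H|-1$.

Call $a\in\{0,\ldots,4\}^m$ \emph{odd} if it has an odd entry. We compute the coefficient of $z^{[a]}$ for odd $a$. The ones in the binary expansion of any $[a']$ lie in positions $0,1,2$ modulo $L$, and multiplication by $2^s$ rotates them by $s$. So the terms with $3\leq s\leq L-3$ do not contribute. For $|s|\leq2$, since $q\geq64$, the congruence $2^s[a']\equiv[a]$ means that $2^sa'=a$ as vectors. As $a$ is odd, this forces $s\leq0$. Hence
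\[ G_a+G_{2a}^{1/2}+G_{4a}^{1/4}=0. \]
Every nonzero vector in $\{0,\ldots,4\}^m$ is $a$, $2a$ or $4a$ for a unique odd $a$. We therefore have the polynomial identity
\[ G=Q^2+Q+G_0,\qquad\text{where }Q=\sum_{a\text{ odd}}\big(G_aT^a+G_{4a}^{1/2}T^{2a}\big). \]
This identity shows that $Q$ has degree at most $2$ in each variable. Over the algebraic closure of $F$, it factors as
\[ (\hat N-c)\,\hat g=(Q+\mu)(Q+\mu+1),\qquad\text{where }\mu^2+\mu=G_0. \]

Next we check that $\hat N-c$ is irreducible over the algebraic closure. As a quadratic in $T_0$, it equals $A\cdot(T_0+\xi_0)(T_0+\xi_m)-c$, where $A$ is a polynomial in the other variables. The two leading coefficients are multiples of $A$, and the constant coefficient is $-c$ modulo $A$, so the quadratic is primitive. The prime $T_1+\xi_1$ divides $A$ exactly once. So Eisenstein's criterion applies to the reversed quadratic.

Thus $\hat N-c$ divides one of the two factors, say $Q+\mu$. Since $\hat N-c$ has degree exactly $2$ in every variable, we get $Q+\mu=\lambda(\hat N-c)$ for a scalar $\lambda$. Then $\hat g=\lambda^2(\hat N-c)+\lambda$, so $g$ is flat on $\Pi_y$.
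\end{proof}

Lemma~\ref{lem:binary} now follows from Lemma~\ref{lem:sufficient}. \qed

\section{Conclusion}
For every power of two $\ell\geq2$, we have shown that list recovery of Reed-Solomon codes passes from polynomial time to NP-completeness at rate $1/\ell$. We end with three questions that our methods do not answer.
\begin{enumerate}
\item Lemmas~\ref{lem:cube} and~\ref{lem:core} use the fact that squaring is additive. Does Theorem~\ref{thm:main} have an analog in every fixed characteristic? By~\cite{Jer26}, some restriction on the characteristic is necessary unless $\mathrm{P}=\mathrm{NP}$.
\item Is ordinary decoding ($\ell=1$) NP-hard at a constant gap from capacity? A reduction of our kind would need $\exp(n^{\Omega(1)})$ codewords in one Hamming ball, whereas the constructions of~\cite{AGG26,Zhu26} give $n^{\Omega(\log n)}$.
\item Theorem~\ref{thm:binary}(b) uses unequal weights. Is it NP-hard to find the nearest codeword of a BCH code in plain Hamming distance?
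\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AGG26} O. Alrabiah, R. Goyal, and V. Guruswami. Combinatorial limitations of list-decoding Reed-Solomon codes. arXiv:2611.07607, 2026.
\bibitem{BMT78} E. Berlekamp, R. McEliece, and H. van Tilborg. On the inherent intractability of certain coding problems. \emph{IEEE Trans. Inf. Theory}, 1978.
\bibitem{BN00} D. Bleichenbacher and P. Nguyen. Noisy polynomial interpolation and noisy Chinese remaindering. In \emph{EUROCRYPT}, 2000.
\bibitem{BCPZZ26} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, and K. Z. Zheng. Algorithmic list decoding of Reed-Solomon codes up to capacity. arXiv:2609.08005, 2026.
\bibitem{CW07} Q. Cheng and D. Wan. On the list and bounded distance decodability of Reed-Solomon codes. \emph{SIAM J. Comput.}, 2007.
\bibitem{DM17} H. Dau and O. Milenkovic. Optimal repair schemes for some families of full-length Reed-Solomon codes. In \emph{ISIT}, 2017.
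\bibitem{GGG18} V. Gandikota, B. Ghazi, and E. Grigorescu. NP-hardness of Reed-Solomon decoding, and the Prouhet-Tarry-Escott problem. \emph{SIAM J. Comput.}, 2018.
\bibitem{GJ79} M. Garey and D. Johnson. \emph{Computers and Intractability}. Freeman, 1979.
\bibitem{GRS00} O. Goldreich, R. Rubinfeld, and M. Sudan. Learning polynomials with queries: the highly noisy case. \emph{SIAM J. Discrete Math.}, 2000.
\bibitem{GR06} V. Guruswami and A. Rudra. Limits to list decoding Reed-Solomon codes. \emph{IEEE Trans. Inf. Theory}, 2006.
\bibitem{GS99} V. Guruswami and M. Sudan. Improved decoding of Reed-Solomon and algebraic-geometry codes. \emph{IEEE Trans. Inf. Theory}, 1999.
\bibitem{GV05} V. Guruswami and A. Vardy. Maximum-likelihood decoding of Reed-Solomon codes is NP-hard. \emph{IEEE Trans. Inf. Theory}, 2005.
\bibitem{GW17} V. Guruswami and M. Wootters. Repairing Reed-Solomon codes. \emph{IEEE Trans. Inf. Theory}, 2017.
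\bibitem{Has01} J. H{\aa}stad. Some optimal inapproximability results. \emph{J. ACM}, 2001.
\bibitem{Jer26} F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes. arXiv:2609.05870, 2026.
\bibitem{KS64} W. Kautz and R. Singleton. Nonrandom binary superimposed codes. \emph{IEEE Trans. Inf. Theory}, 1964.
\bibitem{MS77} F. J. MacWilliams and N. J. A. Sloane. \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.
\bibitem{MBW} J. Mardia, B. Bartan, and M. Wootters. Repairing multiple failures for scalar MDS codes. arXiv:1707.02241, 2017.
\bibitem{NP99} M. Naor and B. Pinkas. Oblivious transfer and polynomial evaluation. In \emph{STOC}, 1999.
\bibitem{WZ26} D. Wan and J. Zhang. NP-hardness of bounded distance decoding for Reed-Solomon codes. arXiv:2609.29120, 2026.
\bibitem{Zhu26} M. Zhu. Superpolynomial lists for Reed-Solomon codes over binary extension fields. arXiv:2610.15815, 2026.
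\end{thebibliography}

\end{document}
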